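\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\B}{\mathrm B}
\newcommand{\CC}{\mathscr C_\infty}
\newcommand{\JJ}{\mathcal J}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Shape and fluctuations of LRP distance]{Shape, fluctuations and oscillations of the chemical distance in long-range percolation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study long-range percolation on $\Z^d$ with connection probabilities asymptotic to $\beta|x-y|^{-s}$, where $d<s<2d$. Biskup and Krieger showed that, if nearest-neighbor edges are present and $\beta$ avoids a countable set, the chemical distance to a typical point at distance $r$ is asymptotic to $\phi_\beta(r)(\log r)^\Delta$, where $\Delta^{-1}:=\log_2(2d/s)$ and $\phi_\beta$ is log-log-periodic. We prove this for every $\beta$ at which there is an infinite cluster, with or without nearest-neighbor edges, and show that $\phi_\beta(r)$ is $C^1$ in $r$ and continuous in $\beta$. The fluctuations of the distance are of order $(\log r)^{\Delta-1}$ and have a Gumbel limit. These results come from a shape theorem: a large intrinsic ball, suitably rescaled, has density profile proportional to $1-\e^{-|z|^{-s}}$. Finally, we disprove the conjecture that $\phi_\beta$ is non-constant for every $\beta$ and every kernel with this decay. In fact, every smooth and strongly convex log-log-periodic scaling law is realized by some kernel.
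\end{abstract}

\maketitle

\section{Introduction and results}

In first passage percolation, and on the infinite cluster of nearest-neighbor percolation, the intrinsic (or chemical) distance is asymptotic to a norm. Large intrinsic balls then have a deterministic shape; see Auffinger, Damron and Hanson~\cite{ADH} and Garet and Marchand~\cite{GM}. This paper describes what replaces these facts when long edges are so abundant that distances are polylogarithmic.

Given a symmetric kernel $J\colon\Z^d\smallsetminus\{0\}\to[0,\infty]$, join distinct $x,y\in\Z^d$ by an edge with probability
\[
\fp(x-y):=1-\e^{-J(x-y)},
\]
independently for all pairs. Let $D(x,y)$ be the graph distance and $\theta$ the probability that the cluster of the origin is infinite. The main case is
\begin{equation}\label{E:kernel}
J=\beta\fq,\qquad\text{where }\beta>0\text{ and }\fq(x)\sim|x|^{-s}\text{ as }|x|\to\infty,
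\end{equation}
for a norm $|\cdot|$ on $\R^d$. We speak of the \emph{connected setting} if, in addition, $\fq=\infty$ on the neighbors of the origin.

Distances are bounded for $s<d$ (Benjamini, Kesten, Peres and Schramm~\cite{BKPS}) and nearly logarithmic for $s=d$ (Coppersmith, Gamarnik and Sviridenko~\cite{CGS}, Wu~\cite{Wu}). They grow as a sublinear power for $s=2d$ (Ding and Sly~\cite{DS}, B\"aumler~\cite{Bau}) and linearly for $s>2d$ (Berger~\cite{Ber2}). We treat the remaining regime $d<s<2d$. The infinite cluster $\CC$ is then unique if it exists (Gandolfi, Keane and Newman~\cite{GKN}). Put
\[
\gamma:=\frac s{2d}\qquad\text{and}\qquad\Delta:=\frac1{\log_2(1/\gamma)}.
\]

Biskup~\cite{B1} proved that $D(0,x)=(\log|x|)^{\Delta+o(1)}$ on $\CC$. In the connected setting, Biskup and Lin~\cite{BL} obtained bounds up to constants, along with a sharp asymptotic for a continuum model. The strongest lattice results we know of are those of Biskup and Krieger~\cite{BK}, also in the connected setting. They constructed positive continuous functions $\phi_\beta$, left-continuous in $\beta$ and with $\phi_\beta(r^\gamma)=\phi_\beta(r)$, such that
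\begin{equation}\label{E:BK}
\forall\ep>0\colon\quad r^{-d}\,\#\Bigl\{x\colon|x|<r,\ \Bigl|\frac{D(0,x)}{\phi_\beta(r)(\log r)^\Delta}-1\Bigr|>\ep\Bigr\}\ \underset{r\to\infty}{\overset P\longrightarrow}\ 0
\end{equation}
for all $\beta$ outside a countable set $\Sigma$. They also showed that $\phi_\beta$ is non-constant once $\beta$ exceeds a $\fq$-dependent threshold. Besides the removal of $\Sigma$, their work leaves open the general percolation setting, the subleading terms, a shape theorem and the expected non-constancy of $\phi_\beta$ for all $\beta$; see \cite[Section~2.2]{BK}. Our first result concerns the distance.

\begin{theorem}\label{T:dist}
Let $d\ge1$ and $s\in(d,2d)$, assume \eqref{E:kernel} and let $\mathcal P$ be the set of $\beta$ for which $\theta>0$. There is a jointly continuous map $(\beta,r)\mapsto\phi_\beta(r)$ from $\mathcal P\times(1,\infty)$ to $(0,\infty)$ such that the following holds for each $\beta\in\mathcal P$, with $L_\beta(r):=\phi_\beta(r)(\log r)^\Delta$.
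\begin{enumerate}
\item The function $\phi_\beta$ is continuously differentiable and $\phi_\beta(r^\gamma)=\phi_\beta(r)$. The function $t\mapsto L_\beta(\e^t)$ is convex and $rL_\beta'(r)\asymp(\log r)^{\Delta-1}$.
\item There are numbers
\begin{equation}\label{E:center}
a_\beta(r)=L_\beta(r)+O\bigl((\log r)^{\Delta-1}\log\log r\bigr)
\end{equation}
such that, if $r\to\infty$ and $|x|/r\to z\in(0,\infty)$, then conditionally on $0,x\in\CC$,
\begin{equation}\label{E:gumbel}
\frac{D(0,x)-a_\beta(r)}{rL_\beta'(r)}\ \overset{\rm law}\longrightarrow\ \log z+\frac1s\log\mathcal E,
\end{equation}
where $\mathcal E$ is exponential with mean one.
\end{enumerate}
\end{theorem}

Recall that $-\log\mathcal E$ has the standard Gumbel law. The theorem shows that $D(0,x)/L_\beta(|x|)\to1$ in probability, given $0,x\in\CC$, along every sequence $x\to\infty$. In the connected setting this yields \eqref{E:BK} for all $\beta>0$. Our $\phi_\beta$ agrees with that of~\cite{BK} off $\Sigma$, and so everywhere by left-continuity. Thus $\Sigma$ can be taken empty.

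Next we ask which functions occur as $\phi_\beta$. Up to closure, the only constraints are the periodicity and convexity in Theorem~\ref{T:dist}(1).

\begin{theorem}\label{T:any}
Let $d\ge1$, $s\in(d,2d)$ and $\beta>0$, and let $|\cdot|$ be any norm. Let $\LL\colon(0,\infty)\to(0,\infty)$ be a $C^3$ function with $\LL''>0$ and $\LL(t)=2\LL(\gamma t)$. Then there is a symmetric $\fq$, with $\fq(x)\sim|x|^{-s}$ and $\fq=\infty$ on the neighbors of the origin, such that $L_\beta(r)=\LL(\log r)$ for all $r>1$.
\end{theorem}

The choice $\LL(t):=t^\Delta$ gives:

\begin{corollary}\label{C:const}
For every $\beta>0$ there is a kernel $\fq$ satisfying the assumptions of~\cite{BK} for which $\phi_\beta$ is constant.
\end{corollary}

So the conjectured non-constancy for all $\beta$ is false in the setting of~\cite{BK}, and the threshold in their result cannot be made uniform in $\fq$. We do not decide what happens for the particular kernel that equals $|x|^{-s}$ off the neighbors of the origin.

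Both theorems are derived from a description of the intrinsic balls
\[
\B(x,n):=\{y\in\Z^d\colon D(x,y)<n\}.
\]
For Theorem~\ref{T:any} we need this description under the weaker assumption
\begin{equation}\label{E:RV}
J(x)\sim\JJ(|x|),\qquad\text{where $\JJ$ is regularly varying with index $-s$}.
\end{equation}

\begin{theorem}[Shape theorem]\label{T:shape}
Let $d\ge1$ and $s\in(d,2d)$, and assume \eqref{E:RV} and $\theta>0$. Put $\kappa:=\int_{\R^d}(1-\e^{-|z|^{-s}})\,\dd z$ and define $R_n$ by $E\,\#\B(0,n)=\theta^2\kappa R_n^d$. Then, almost surely on $\{0\in\CC\}$,
\begin{equation}\label{E:shape}
\frac1{R_n^d}\sum_{x\in\B(0,n)}g(x/R_n)\ \underset{n\to\infty}\longrightarrow\ \theta\int_{\R^d}g(z)\bigl(1-\e^{-|z|^{-s}}\bigr)\dd z
\end{equation}
for all bounded continuous $g$. Moreover, if $|x|/R_n\to z\in(0,\infty)$, then
\begin{equation}\label{E:point}
P\bigl(D(0,x)<n\bigr)\ \underset{n\to\infty}\longrightarrow\ \theta^2\bigl(1-\e^{-z^{-s}}\bigr).
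\end{equation}
\end{theorem}

Thus the ball has no sharp boundary, but the level sets of its density are spheres of the norm $|\cdot|$. On $\{0\in\CC\}$, its volume is asymptotic to a deterministic sequence with no random prefactor.

\section{Main ideas, connections and open questions}

\subsection{Heuristics for the volume recursion}
This subsection is informal except for its notation, which is used throughout. Let
\[
\alpha:=\frac ds\in(\tfrac12,1)\qquad\text{and}\qquad\rho:=\frac1\Delta,\qquad\text{so that}\qquad2^\rho=2\alpha=\gamma^{-1}.
\]
Put $b(n):=\#\B(0,n)$ and $V(n):=Eb(n)$. Note that $b(0)=0$, $b(1)=1$, and $b(n)$ counts the endpoints of paths from $0$ with at most $n$ \emph{vertices}. For $n\ge1$ let $f(n):=\log V(n)$.

A \emph{growth sequence} is a non-decreasing sequence $a$ with $a(0)=0$. Writing $\nabla a(k):=a(k)-a(k-1)$, we set
\[
\Lambda_n(a,a'):=\sum_{j+k\le n}\nabla a(j)\nabla a'(k)=\sum_{k=1}^{n-1}a(n-k)\nabla a'(k)
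\]
and abbreviate $\Lambda_n:=\Lambda_n(V,V)$. We also put
\[
(g\oplus g)(n):=\max_{j+k=n}\,[g(j)+g(k)],\qquad g_3(n):=\max_{i+j+k=n}\,[g(i)+g(j)+g(k)].
\]
In such sums and maxima all indices are positive integers.

A path with at most $n$ vertices from $0$ to a distant point $y$ should contain a single edge of length close to $|y|$, all other edges being far shorter. The number of candidates for that edge is about $\Lambda_n(b,b')$, where $b'$ records the volumes around $y$. Hence $y$ belongs to $\B(0,n)$ with conditional probability about $1-\exp\{-\beta|y|^{-s}\Lambda_n(b,b')\}$. Summation over $y$ suggests
\[
b(n)\approx\kappa\beta^\alpha\,E'\bigl[\Lambda_n(b,b')^\alpha\bigr],
\]
where $E'$ averages over $b'$. The right side is monotone in $b$ and homogeneous of degree $\alpha<1$. Such maps contract ratios, a classical fact due to Thompson~\cite{Tho}. The random initial data are therefore forgotten, and one expects $V(n)\sim\mathrm{const}\cdot\Lambda_n^\alpha$.

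A convolution equation of this type, and an occupation profile with a power tail, were derived non-rigorously by Hallatschek and Fisher~\cite{HF} for long-range dispersal. Chatterjee and Dey~\cite{CD} found the growth exponents of that model. On the logarithmic scale the equation reads $f\approx\alpha(f\oplus f)$, which is the recursion behind the exponent sequence of~\cite{BK}. Every concave $F$ with $F(2t)=2\alpha F(t)$ solves its continuous version. The solution that is selected depends on all scales, and small changes of the kernel are amplified by the recursion. To prove Theorem~\ref{T:any}, we let the kernel at each scale correct the error inherited from smaller scales, and we show that these corrections tend to zero.

\subsection{Remarks and connections}

\noindent(1) \textsl{The second-order term}: For the continuum model, \cite[Conjecture~1.5]{BL} proposes that $D(0,rx)$ equals $L(r)+(1+o(1))\psi(r)(\log|x|)(\log r)^{\Delta-1}$ in probability. On the lattice, \eqref{E:gumbel} confirms this dependence on $x$, with $\psi(r)=rL_\beta'(r)/(\log r)^{\Delta-1}$. The expansion itself fails there, because the fluctuations have the same order as the proposed term. The error bound in \eqref{E:center} is attained by the kernels of Theorem~\ref{T:any}; see the end of Section~\ref{S:any}.

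\smallskip\noindent(2) \textsl{Cusps}: The $\beta\to\infty$ limit of $(\log\beta)^\Delta\phi_\beta$ computed in~\cite{BK} has corners. By Theorem~\ref{T:dist}(1), these are absent at every finite $\beta$.

\smallskip\noindent(3) \textsl{Relation to earlier methods}: Splitting a path at a long edge to bound $V$ is an idea of Trapman~\cite{Tra}, developed in~\cite{B2,BK}. Lemma~\ref{L:apriori}(2) is a version of it with fractional moments. The dyadic structure of paths is from~\cite{B1}, and the construction of a convex scaling function as an almost monotone limit is from~\cite{BL}. We do not use the restricted distance of~\cite{BL,BK}. Its comparison with $D$ requires a change of $\beta$, which is the source of the set $\Sigma$. The only earlier result on distances used in our proofs is \cite[Theorem~1.1]{B1}.

\smallskip\noindent(4) \textsl{Open questions}: Non-constancy of $\phi_\beta$ for all $\beta$ may still hold for the exact power kernel. By Corollary~\ref{C:const}, a proof must use more than the asymptotic decay of $\fq$. We also do not treat the diameter of large boxes.

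\section{Proof of Theorem~\ref{T:shape}: logarithmic scale}\label{S:log}

In this section and the next we assume \eqref{E:RV} and $\theta>0$. The letters $c,C$ denote positive constants that may change from line to line. For the standard facts on regular variation (monotone equivalents, uniform convergence and Potter's bounds) we refer to \cite[Section~1.5]{BGT}.

\subsection{Preliminaries}
We may take $\JJ$ positive, continuous and non-increasing on $[0,\infty)$. For $A\subseteq\Z^d$ and $t\ge0$ put
\[
\Psi_A(t):=\sum_{y\in A}\bigl(1-\e^{-t\JJ(|y|)}\bigr),\qquad\Psi:=\Psi_{\Z^d}.
\]
These functions are non-decreasing, concave and zero at zero, hence subadditive. If $R\to\infty$ and $t\JJ(R)\to w\in[0,\infty)$, and if $Q$ is a box or all of $\R^d$, then
\begin{equation}\label{E:Psi}
R^{-d}\,\Psi_{RQ\cap\Z^d}(t)\to\int_Q\bigl(1-\e^{-w|z|^{-s}}\bigr)\dd z.
\end{equation}
In particular, $\Psi$ is regularly varying with index $\alpha$. With $\bar\alpha:=(1+\alpha)/2$, Potter's bounds give, for each $\ep>0$,
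\begin{equation}\label{E:Potter}
\Psi(Mt)\le M^{\bar\alpha}\bigl[(1+\ep)\Psi(t)+C_\ep\bigr],\qquad M\ge1,\ t\ge0.
\end{equation}

The form $\Lambda_n$ is symmetric and bilinear. It is monotone in one argument when the other is a growth sequence. For growth sequences $a,a'$,
\begin{equation}\label{E:Lam}
\max_{j+k=n}a(j)a'(k)\le\Lambda_n(a,a')\le\sum_{j+k=n}a(j)a'(k)\qquad\text{and}\qquad\Lambda_n(\mathbf 1,a')\le a'(n),
\end{equation}
where $\mathbf 1(k):=1$ for $k\ge1$ and $\mathbf 1(0):=0$. Let $b'$ be an independent copy of $b$, let $E'$ be the expectation over $b'$ and define
\[
\TT_Aa(n):=E'\,\Psi_A\bigl(\Lambda_n(a,b')\bigr),\qquad\TT:=\TT_{\Z^d}.
\]
Finally, let $u(n):=\alpha^{-1}\log E[b(n)^\alpha]$. This is non-decreasing and $0\le u\le f$.

\begin{lemma}\label{L:apriori}
The following hold, with deterministic error terms that depend only on $n$ and $J$.
\begin{enumerate}
\item $f(n+1)\le f(n)+f(2)$ and $f(n)\ge n^{\rho-o(1)}$.
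\item $f(n)\le\alpha(u\oplus u)(n)+o(f(n))$. If $\fp(x)\le C|x|^{-s}$ for all $x$, the error term is at most $C'\log n$, where $C'$ depends on $J$ only through $C$.
\item If $a$ is a growth sequence with $a(1)\ge1$ and $j+k=n$, then
\[
\log\TT a(n)\ge\alpha\bigl[\min\{\log a(j),f(n)\}+u(k)\bigr]-o(f(n)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first bound is the van den Berg--Kesten inequality~\cite{vdBK}, applied to the last edge of a path and the rest of it. For the second we use \cite[Theorem~1.1]{B1}. It states that, if $J$ is finite, $J(x)=|x|^{-s+o(1)}$ with $d<s<2d$ and there is a unique infinite cluster, then $\log D(0,x)/\log\log|x|\to\Delta$ in probability given $0,x\in\CC$. As $P(0,x\in\CC)\ge\theta^2$ by the Harris inequality, summation over $x$ gives the claim.

If $J(x_0)=\infty$ for some $x_0$, we first lower all infinite values to a large constant. This decreases $f$ and keeps $\theta>0$. For $d=1$ the latter follows from Newman and Schulman~\cite{NS}, applied on $x_0\Z$. For $d\ge2$ it follows from anisotropic bond percolation on the square lattice spanned by $x_0$ and a non-collinear $x_1$ with $\fp(x_1)>0$.

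(2) Suppose $0<D(0,y)<n$. A geodesic from $0$ to $y$ has an edge of length at least $|y|/n$. That edge starts in $S_j:=\B(0,j)\smallsetminus\B(0,j-1)$ for some $j<n$. It ends in the ball $\B'$ of radius $n-j$ around $y$ in the graph with $\B(0,j)$ deleted.

Reveal the edges incident to $\B(0,j-1)$, which determines $\B(0,j)$. Given these, $\#\B'$ is stochastically dominated by $b'(n-j)$. Finding $\B'$ does not reveal any edge between $S_j$ and $\B'$. So if $\fp(x)\le C|x|^{-d/\zeta}$ for some $\zeta<1$, then
\[
P\bigl(D(0,y)<n\bigr)\le\sum_{j+k=n}E\min\bigl\{1,\,C\,b(j)b'(k)(n/|y|)^{d/\zeta}\bigr\}.
\]
Summing over $y$ and writing $\chi_k(\zeta):=\log E[b(k)^\zeta]$, we get
\[
f(n)\le\max_{j+k=n}[\chi_j(\zeta)+\chi_k(\zeta)]+C'\log n.
\]
The case $\zeta=\alpha$ is the second assertion. The function $\chi_k$ is convex, non-negative and non-decreasing on $[0,1]$, with $\chi_k(1)=f(k)$. Therefore
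\begin{equation}\label{E:chi}
|\chi_k(\zeta)-\alpha u(k)|\le\frac{|\zeta-\alpha|}{1-\alpha}f(k),\qquad\zeta\in[0,1].
\end{equation}
Every $\zeta\in(\alpha,1)$ is admissible and $\log n=o(f(n))$, so the first assertion follows.

(3) For $\zeta<\alpha$ we have $\Psi(t)\ge c_\zeta t^\zeta$ when $t\ge1$. Combine this with \eqref{E:Lam} and \eqref{E:chi}, and let $\zeta\uparrow\alpha$.
\end{proof}

Let $G$ and $G_u$ be the least concave majorants on $[0,\infty)$ of $f$ and $u$, with $f(0):=u(0):=0$. By Lemma~\ref{L:apriori}(2), $(1-\ep)f(n)\le2\alpha G_u(n/2)+C_\ep$. The right side is concave in $n$, so
\begin{equation}\label{E:G}
G(2t)\le(2\alpha+o(1))\,G_u(t)\le(2\alpha+o(1))\,G(t),\qquad t\to\infty.
\end{equation}
With Lemma~\ref{L:apriori}(1) this gives $G(t)=t^{\rho+o(1)}$. If $\fp(x)\le C|x|^{-s}$, the same argument and an iteration yield
\begin{equation}\label{E:G2}
G(2t)\le2\alpha G(t)+C'\log(2+t),\qquad(2\alpha)^{-m}G(2^mt)\le G(t)+C''\log(2+t).
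\end{equation}
In particular, $f(n)=O(n^\rho)$ in that case.

\subsection{Key proposition}
We now make the single-edge picture precise. The only hypothesis is an upper bound on expected volumes.

\begin{proposition}\label{P:key}
For each $c_0\in(0,1)$ there are $c_1>0$ and $\ep_n\to0$ with the following property. Let $n$ be large and let $N\ge n^{\rho/2}$ satisfy
\begin{equation}\label{E:H}
f_3(n)\le(2/\alpha-1-c_0)N.
\end{equation}
Then:
\begin{enumerate}
\item For each $A\subseteq\Z^d$, with probability at least $1-\e^{-c_1N}$,
\[
\bigl|\#(\B(0,n)\cap A)-\TT_Ab(n)\bigr|\le\ep_n\TT_Ab(n)+\e^{(1-c_1)N}.
\]
\item $|V(n)-E\,\TT b(n)|\le\ep_nE\,\TT b(n)+\e^{(1-c_1)N}$.
\item If $|y|^d\ge\e^{(1-c_1)N}$, then $\bigl|P(D(0,y)<n)-E[1-\e^{-\JJ(|y|)\Lambda_n(b,b')}]\bigr|\le\ep_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eta:=c_0/8$ and $c_1:=\eta/8$. Define $\ell$ and $r$ by $\ell^d=\e^{(1-\eta)N}$ and $r^d=\e^{(1-\eta/2)N}$. All error terms below are uniform in $N\ge n^{\rho/2}$; for instance, $n\ell=o(r)$. Call an edge \emph{long} if its length exceeds $\ell$, and \emph{short} otherwise. Let $b^\ell_y(k)$ be the volume of the ball of radius $k$ around $y$ in the graph of short edges, and write $b^\ell:=b^\ell_0$. For large $n$,
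\[
\pi:=\sum_{|x|>\ell}\fp(x)\le\e^{(1-1/\alpha+\eta)N}\qquad\text{and}\qquad\Gamma:=n^2\e^{f_3(n)}\pi\le\e^{(1/\alpha-6\eta)N}.
\]

\emph{Step 1: Paths with two long edges.} Let $\mathcal D_y$ be the event that $0$ is joined to $y$ by a self-avoiding path with at most $n$ vertices and at least two long edges. Cut the path at two such edges and apply the van den Berg--Kesten inequality. This gives
\begin{equation}\label{E:two}
\sum_yP(\mathcal D_y)\le\Gamma\pi\le\e^{(1-5\eta)N}\qquad\text{and}\qquad P(\mathcal D_y)\le2\Gamma\max_{|x|\ge|y|/n}\fp(x).
\end{equation}
For the second bound, one of the two edges is taken to be a longest edge of the path, and its probability is bounded by the maximum. Cutting at one long edge gives
\begin{equation}\label{E:trunc}
E\bigl[b(m)-b^\ell(m)\bigr]\le\pi\sum_{j+k=m}V(j)V(k).
\end{equation}
The difference $Z:=\Lambda_n(b,b')-\Lambda_n(b^\ell,b'^\ell)$ equals $\Lambda_n(b-b^\ell,b')+\Lambda_n(b^\ell,b'-b'^\ell)$. It is therefore non-negative, and \eqref{E:trunc} and Jensen's inequality show
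\begin{equation}\label{E:Z}
EZ\le2\Gamma\qquad\text{and}\qquad E\Psi(Z)\le\Psi(2\Gamma)\le\e^{(1-2\eta)N}.
\end{equation}

\emph{Step 2: Paths with one long edge.} Let $|y|>r$. Let $\mathcal A_y$ be the event that, for some $j+k\le n$, an edge joins the short-edge ball of radius $j$ around $0$ to the short-edge ball of radius $k$ around $y$. Since $|y|>n\ell$,
\[
\mathcal A_y\subseteq\{D(0,y)<n\}\subseteq\mathcal A_y\cup\mathcal D_y.
\]
Given the short edges, exactly $\Lambda_n(b^\ell,b^\ell_y)$ pairs of vertices can carry the joining edge. All of them are long, of length $(1+o(1))|y|$. Hence
\begin{equation}\label{E:Ay}
P(\mathcal A_y\,|\,\text{short edges})=1-\exp\bigl\{-(1+o(1))\JJ(|y|)\Lambda_n(b^\ell,b^\ell_y)\bigr\}.
\end{equation}
Let $\mathscr G$ be generated by the short edges inside $\{x\colon|x|\le n\ell\}$. Up to radius $n$, the sequence $b^\ell$ is $\mathscr G$-measurable and $b_y^\ell$ is independent of $\mathscr G$. Claim (3) now follows from \eqref{E:two}, \eqref{E:Z} and \eqref{E:Ay}, because $\Gamma\JJ(|y|/n)\le\e^{(c_1/\alpha-6\eta+o(1))N}\to0$.

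\emph{Step 3: Concentration.} Let $X:=\sum_{y\in A,\,|y|>r}1_{\mathcal A_y}$ and $M:=E(X|\mathscr G)$. By \eqref{E:Ay} and the concavity and subadditivity of $\Psi_A$,
\[
|M-\TT_Ab(n)|\le o(1)\,\TT_Ab(n)+E'\Psi(Z)+Cr^d.
\]
Moreover, $0\le\#(\B(0,n)\cap A)-X\le Cr^d+\sum_y1_{\mathcal D_y}$. Taking expectations proves (2).

If $|y-y'|>2n\ell$, then $\mathcal A_y$ and $\mathcal A_{y'}$ are independent given $\mathscr G$. So
\begin{equation}\label{E:var}
\operatorname{Var}(X|\mathscr G)\le C(n\ell)^dM.
\end{equation}
Since $(M+\e^N)^2\ge4M\e^N$, Chebyshev's inequality gives
\[
P\bigl(|X-M|>\e^{-\eta N/4}(M+\e^N)\bigr)\le Cn^d\e^{-\eta N/2}.
\]
By Markov's inequality, each of $E'\Psi(Z)$ and $\sum_y1_{\mathcal D_y}$ exceeds $\e^{(1-\eta)N}$ with probability at most $\e^{-\eta N}$. This proves (1).
\end{proof}

The hypothesis \eqref{E:H} follows from the recursion itself. Call a non-negative, non-decreasing sequence $g$ \emph{$\ep$-stationary up to $n$} if
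\[
|g(m)-\alpha(g\oplus g)(m)|\le\ep g(n),\qquad2\le m\le n.
\]

\begin{lemma}\label{L:three}
There are $\ep_0,c_0\in(0,1)$, depending only on $\alpha$, such that $g_3(n)\le(2/\alpha-1-2c_0)g(n)$ whenever $g$ is $\ep_0$-stationary up to $n\ge4$.
\end{lemma}

\begin{proof}
We may normalize $g(n)=1$. From $g(m)\le\alpha[g(m)+g(\lfloor m/2\rfloor)]+\ep_0$, used twice, we get $g(\lfloor n/4\rfloor)\ge(1-\alpha)^2-O(\ep_0)$. Put $m:=\lfloor2n/3\rfloor$ and $l:=n-m$, and let $j\le k$ attain $(g\oplus g)(m)$. Then $j\le l$, and so $g(j+l)\ge2\alpha g(j)-\ep_0$. Splitting $n$ as $(j+l)+k$ gives
\[
1-g(m)\ge\alpha[g(j+l)-g(j)]-2\ep_0\ge(\alpha-\tfrac12)(1-\alpha)^2-O(\ep_0).
\]
Now take any $i\le j\le k$ with sum $n$. Then $i+j\le m$ and
\[
g(i)+g(j)+g(k)\le\tfrac1\alpha g(i+j)+g(k)+O(\ep_0)\le\bigl(\tfrac1\alpha-1\bigr)g(m)+\tfrac1\alpha+O(\ep_0).
\]
The claim follows for small $\ep_0$.
\end{proof}

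From now on $c_0$ is this constant and $c_1$ is the corresponding constant of Proposition~\ref{P:key}.

\subsection{Typical versus expected volume}
The goal of this subsection is:

\begin{proposition}\label{P:log}
We have $f(n)\sim\alpha(f\oplus f)(n)$. Almost surely on $\{0\in\CC\}$, also $\log b(n)\sim f(n)$.
\end{proposition}

The proof is by induction on $n$. The next lemma provides a scale at which to start.

\begin{lemma}\label{L:start}
For each $\ep\in(0,1)$ there are arbitrarily large $K$ such that $f$ is $\ep$-stationary up to $K$ and
\[
P\bigl(\log b(m)\ge f(m)-\ep f(K)\text{ for all }1\le m\le K\bigr)\ge2\e^{-\ep f(K)}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: A scaling limit.} Let $w(t):=\log[2\alpha G(t)/G(2t)]$. By \eqref{E:G}, $w(t)\ge-o(1)$ as $t\to\infty$. For fixed $t>0$, the sum $\sum_{m<M}w(2^mt)$ telescopes and is $o(M)$, since $G(t)=t^{\rho+o(1)}$. So the Ces\`aro means of $|w(2^mt)|$ tend to zero. By a diagonal argument, there is a sequence of integers $K\to\infty$ along which $w(Kt)\to0$ for all rational $t>0$.

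The functions $G(K\cdot)/G(K)$ are concave and lie between $\min\{1,t\}$ and $\max\{1,t\}$. Along a subsequence they converge to a concave $F$ with $F(1)=1$ and $F(2t)=2\alpha F(t)$. As $F(0+)=0$, the convergence is uniform on compact subsets of $[0,\infty)$. By \eqref{E:G}, $G_u(K\cdot)/G(K)$ has the same limit. All limits below are taken along this subsequence.

\emph{Step 2: Removing the majorant.} Call $t>0$ \emph{attained} if there are integers $k=k(K)$ with $k/K\to t$ and $u(k)/G(K)\to F(t)$. The attained points form a closed subset of $(0,\infty)$. For such $k$, H\"older's inequality and $f\le G$ give
\begin{equation}\label{E:PZ}
P\bigl(b(k)^\alpha\ge\tfrac12\e^{\alpha u(k)}\bigr)\ge\bigl(\tfrac12\e^{\alpha[u(k)-f(k)]}\bigr)^{1/(1-\alpha)}=\e^{-o(G(K))}.
\end{equation}
We claim that every $t>0$ is attained.

Suppose first that $t$ is the unique maximizer of $F(t)-\lambda t$ for some $\lambda>0$. Let $k$ maximize $u(k)-\lambda kG(K)/K$. Then $u(k)=G_u(k)$, and $k$ also maximizes the same expression with $G_u$ in place of $u$. By concavity $k/K\to t$, so $t$ is attained. All but countably many $\lambda$ have a unique maximizer. By closedness, every $t$ that is not interior to an interval on which $F$ is affine is therefore attained.

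Next suppose that $t\le t'$ are attained, via $k$ and $k'$, and that $F$ is affine on $[t,t']$. Then $F(t+t')=\alpha[F(t)+F(t')]$. Let $n:=k+k'$. By Step~1, $G$ is $o(1)$-stationary up to $n$, so Lemma~\ref{L:three} gives \eqref{E:H} with $N:=G(n)$. On the event in \eqref{E:PZ}, Lemma~\ref{L:apriori}(3) gives $\log\TT b(n)\ge(1-o(1))N$. By Proposition~\ref{P:key}(1), we then have $\log b(n)\ge(1-o(1))N$ with probability at least $\e^{-o(N)}-\e^{-c_1N}$. Hence $u(n)\ge(1-o(1))N$, and $t+t'$ is attained.

Finally, let $I$ be a maximal interval on which $F$ is affine. By the scaling relation, $I$ is a compact subset of $(0,\infty)$ and each $2^{-m}I$ is also maximal. The endpoints of $2^{-m}I$ are thus attained. Applying the previous paragraph $m$ times shows that the $2^m+1$ equally spaced points of $I$ are attained. The claim follows by closedness.

\emph{Step 3: Conclusion.} By Step~2, monotonicity and $u\le f\le G$, we have $f(\lfloor Kt\rfloor)/G(K)\to F(t)$ uniformly on $[0,1]$. So $f$ is $o(1)$-stationary up to $K$. Consider the finitely many $t\in(0,1)$ for which $F(t)$ is a multiple of $\ep/2$. The corresponding events in \eqref{E:PZ} are increasing, so by the Harris inequality they all occur with probability $\e^{-o(G(K))}$. When they do, the monotonicity of $b$ gives $\log b(m)\ge f(m)-(\ep/2+o(1))f(K)$ for all $1\le m\le K$.
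\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:log}]
Fix $\ep<\min\{\ep_0/5,c_1/2\}$ and a large $K$ as in Lemma~\ref{L:start}. Let $\Omega_K$ be the event in that lemma, and for $n>K$ put $\Omega_n:=\Omega_{n-1}\cap\{\log b(n)\ge(1-\ep)f(n)\}$. We show by induction on $n\ge K$ that $f$ is $5\ep$-stationary up to $n$ and
\begin{equation}\label{E:Omega}
P(\Omega_n)\ge2\e^{-\ep f(K)}-\sum_{K<m\le n}\e^{-c_1f(m)}.
\end{equation}
For large $K$ the right side is at least $\e^{-\ep f(K)}$, because $f$ is non-decreasing and $\sum_m\e^{-c_1f(m)/2}<\infty$.

Assume both statements for $n-1$. Lemma~\ref{L:three} and the bound $f_3(n)\le f_3(n-1)+f(2)$ give \eqref{E:H} with $N:=f(n)$. Let $H:=\alpha\max_{j+k=n}[f(j)+u(k)]$. By Lemma~\ref{L:apriori}(2), $H\ge(1-o(1))f(n)$. By Lemma~\ref{L:apriori}(3) and Proposition~\ref{P:key}(1),
\[
\log b(n)\ge H-(\alpha\ep+o(1))f(n)
\]
holds on $\Omega_{n-1}$ outside an event of probability $\e^{-c_1f(n)}$. Since $\alpha<1$, the right side exceeds $(1-\ep)f(n)$ if $K$ is large. This proves \eqref{E:Omega}.

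Taking the expectation of $b(n)$ on the same event gives $f(n)\ge H-2\ep f(n)$. Taking the expectation of $b(k)^\alpha$ on $\Omega_{n-1}$ gives $u(k)\ge f(k)-3\ep f(n)$ for $k<n$. Hence $f(n)\ge\alpha(f\oplus f)(n)-5\ep f(n)$. The opposite bound is in Lemma~\ref{L:apriori}(2), so the induction is complete.

As $\ep$ is arbitrary, $f\sim\alpha(f\oplus f)$. By \eqref{E:Omega}, $\liminf_n\log b(n)/f(n)\ge1-\ep$ with positive probability. By ergodicity, almost surely the balls around some vertex $x$ obey this bound, and necessarily $x\in\CC$. If $0\in\CC$, then $\B(x,n)\subseteq\B(0,n+D(0,x))$. Since $f$ has bounded increments, the bound passes to the origin. The matching upper bound follows from Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\section{Proof of Theorem~\ref{T:shape}: sharp asymptotic}

By Proposition~\ref{P:log} and Lemma~\ref{L:three}, Proposition~\ref{P:key} applies with $N=f(n)$ for all large $n$. Part (1) and the Borel--Cantelli lemma give the first statement below. Part (2) and Jensen's inequality give the second:
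\begin{equation}\label{E:fixed}
b(n)\sim\TT b(n)\ \text{ a.s.\ on }\{0\in\CC\},\qquad V(n)\le(1+o(1))\,\TT V(n).
\end{equation}
We exploit these through a comparison principle.

\begin{lemma}\label{L:compare}
Let $a$ and $\tilde a$ be growth sequences with $a(1)=\tilde a(1)=1$. Suppose that
\[
a(n)\le(1+o(1))\TT a(n),\qquad\tilde a(n)\sim\TT\tilde a(n),\qquad\log\tilde a(n)\sim f(n).
\]
Then $\limsup_na(n)/\tilde a(n)\le1$.
\end{lemma}

\begin{proof}
Let $M_n:=\max_{1\le j<n}a(j)/\tilde a(j)\ge1$. Then $\Lambda_n(a,b')\le M_n\Lambda_n(\tilde a,b')$, and \eqref{E:Potter} gives $a(n)/\tilde a(n)\le3M_n^{\bar\alpha}$ for large $n$. As $\bar\alpha<1$, the ratio is bounded. Let $M$ be its limit superior and take $M'>\max\{M,1\}$. Then $a\le M'\tilde a+C\mathbf 1$, so by \eqref{E:Lam} and subadditivity,
\[
\TT a(n)\le E'\Psi\bigl(M'\Lambda_n(\tilde a,b')\bigr)+\Psi\bigl(CV(n)\bigr).
\]
The last term is $\e^{(\alpha+o(1))f(n)}=o(\tilde a(n))$. Now \eqref{E:Potter} yields $M\le(M')^{\bar\alpha}$, which forces $M\le1$.
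\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:shape}]
Fix one realization $v$ of $b$ with $v\sim\TT v$ and $\log v\sim f$. By \eqref{E:fixed} and Lemma~\ref{L:compare}, $V\le Cv$. Applying the lemma in both directions also gives $b(n)/v(n)\to\iota:=1_{\{0\in\CC\}}$ almost surely. Let $\iota'$ be the corresponding indicator for $b'$.

Write $\bar\Lambda_n:=\Lambda_n(v,v)$. By \eqref{E:Lam} and Proposition~\ref{P:log}, $\bar\Lambda_n\ge\e^{(1/\alpha-o(1))f(n)}$, so $v(n)=o(\bar\Lambda_n)$. For each $\ep>0$ we have $|b-\iota v|\le\ep v+C\mathbf 1$ with a random $C$. Bilinearity, monotonicity and \eqref{E:Lam} therefore give, almost surely,
\begin{equation}\label{E:ratios}
\Lambda_n(b,b')/\bar\Lambda_n\to\iota\iota'\qquad\text{and}\qquad\Lambda_n(v,b')/\bar\Lambda_n\to\iota'.
\end{equation}
Both ratios are bounded in $L^1$ because $V\le Cv$. By \eqref{E:Potter}, the ratios $\Psi(\Lambda_n(b,b'))/\Psi(\bar\Lambda_n)$ and $\Psi(\Lambda_n(v,b'))/\Psi(\bar\Lambda_n)$ are then uniformly integrable, and they have the same limits. Proposition~\ref{P:key}(2) and $v\sim\TT v$ now show
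\[
V(n)\sim\theta^2\Psi(\bar\Lambda_n)\qquad\text{and}\qquad v(n)\sim\theta\Psi(\bar\Lambda_n).
\]
By \eqref{E:Psi} and the definition of $R_n$, the first relation means $\bar\Lambda_n\JJ(R_n)\to1$. Together with \eqref{E:ratios} and Proposition~\ref{P:key}(3), this proves \eqref{E:point}.

Let $Q$ be a box with rational corners and $A:=R_nQ\cap\Z^d$. By Proposition~\ref{P:key}(1), almost surely $\#(\B(0,n)\cap A)=\TT_Ab(n)+o(R_n^d)$. By \eqref{E:ratios}, \eqref{E:Psi} and bounded convergence, almost surely on $\{0\in\CC\}$,
\[
R_n^{-d}\,\TT_Ab(n)\to\theta\int_Q\bigl(1-\e^{-|z|^{-s}}\bigr)\dd z.
\]
The total masses converge as well, since $b(n)\sim v(n)\sim\theta\kappa R_n^d$. This gives \eqref{E:shape}.
\end{proof}

The proof shows that $V\sim\theta v$, and so $\Lambda_n\sim\theta^2\bar\Lambda_n$. We record the resulting closed recursion for expected volumes:
\begin{equation}\label{E:rec}
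\Lambda_n\,\JJ(R_n)\to\theta^2,\qquad\text{where }\Lambda_n=\Lambda_n(V,V)\text{ and }V(n)=\theta^2\kappa R_n^d.
\end{equation}

\section{Proof of Theorem~\ref{T:dist}}

Assume now \eqref{E:kernel} and $\theta>0$. Then \eqref{E:rec} becomes
\begin{equation}\label{E:rec2}
V(n)\sim\kappa\beta^\alpha\theta^{2-2\alpha}\Lambda_n^\alpha.
\end{equation}
In particular, by \eqref{E:Lam}, $f(j+k)\ge\alpha[f(j)+f(k)]-C$ for all $j,k\ge1$.

\subsection{The scaling function}

\begin{lemma}\label{L:F}
There is a concave increasing $F=F_\beta\colon(0,\infty)\to(0,\infty)$ with $F(2t)=2\alpha F(t)$ and
\begin{equation}\label{E:fF}
F(n)-C\log(2n)\le f(n)\le F(n)+C,\qquad n\ge1.
\end{equation}
\end{lemma}

\begin{proof}
From $f(2n)\ge2\alpha f(n)-C$ we get $G(2t)\ge2\alpha G(t)-C$. Together with \eqref{E:G2}, this shows that $F(t):=\lim_m(2\alpha)^{-m}G(2^mt)$ exists and
\begin{equation}\label{E:FG}
G(t)-C\le F(t)\le G(t)+C''\log(2+t).
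\end{equation}
The function $F$ is concave, unbounded and obeys the scaling relation. It is thus positive and strictly increasing.

It remains to bound $G-f$. Since $G$ is unbounded and sublinear, for large $n$ the point $n/2$ lies in an interval (possibly a point) with positive integer endpoints, on which $G$ is affine and at whose endpoints $G=f$. Let $j$ be the endpoint nearer to $n/2$. Then $k:=n-j$ lies in the same interval, and
\[
f(n)\ge\alpha[f(j)+f(k)]-C=2\alpha G(n/2)-\alpha(G-f)(k)-C.
\]
By \eqref{E:G2}, $(G-f)(n)\le\alpha(G-f)(k)+C\log n$. As $k<n$ and $\alpha<1$, induction gives $(G-f)(n)\le C\log(2n)$.
\end{proof}

By scaling, $F(t)\asymp t^\rho$ and the one-sided derivatives of $F$ are of order $t^{\rho-1}$. A corner of $F$ would be consistent with the recursion for $\oplus$. It is ruled out by the sum in \eqref{E:rec2}.

\begin{lemma}\label{L:C1}
The function $F$ is continuously differentiable.
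\end{lemma}

\begin{proof}
By concavity, it suffices to exclude a point $t_0$ with $\lambda_-:=F'(t_0-)>\lambda_+:=F'(t_0+)$. Extend $V$ by $V(t):=V(\lfloor t\rfloor)$, with $V(t):=0$ for $t<1$. Let $t_m:=2^mt_0$ and
\[
W_m(y):=\e^{-F(t_m)}\,V(t_m+\alpha^{-m}y),\qquad y\in\R.
\]
The one-sided derivatives of $F$ at $t_m$ are $\alpha^m\lambda_\pm$. So \eqref{E:fF} and concavity give
\begin{equation}\label{E:W1}
W_m(y)\le C\e^{\min\{\lambda_-y,\,\lambda_+y\}}.
\end{equation}
Whenever $t_{m+1}+\alpha^{-m-1}y\ge2$, \eqref{E:rec2} gives, with uniform constants,
\begin{equation}\label{E:W2}
W_{m+1}(y)\asymp\Bigl(\int W_m(y/\alpha-y')\,\dd W_m(y')\Bigr)^\alpha.
\end{equation}

\emph{Step 1: A lower bound near the corner.} Put $\lambda:=\frac12(\lambda_-+\lambda_+)$, $\nu:=\frac12(\lambda_--\lambda_+)$ and $S_m:=\sup_y\e^{-\lambda y}W_m(y)$. By \eqref{E:fF}, $S_m\ge W_m(0)\ge\e^{-Cm}$ for large $m$. By \eqref{E:W1}, $\e^{-\lambda y}W_m(y)\le\min\{S_m,C\e^{-\nu|y|}\}$. Fix $\eta\in(0,1)$ with $(2-\eta)\alpha>1$. Then
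\[
\int\e^{-\lambda y}\,\dd W_m(y)=\lambda\int\e^{-\lambda y}W_m(y)\,\dd y\le CS_m^{1-\eta}.
\]
So \eqref{E:W2} yields $S_{m+1}\le CS_m^{(2-\eta)\alpha}$ for large $m$. (The values of $y$ excluded in \eqref{E:W2} have $|y|\ge c(2\alpha)^m$ and do not affect the supremum.) If $S_m$ were small for some large $m$, it would decay doubly exponentially, which is impossible. Hence $S_m\ge c$. By \eqref{E:W1} and monotonicity, there is $y_0>0$ with $W_m(y_0)\ge c$ for all large $m$.

\emph{Step 2: A lower bound to the right of the corner.} Let $\bar y>0$ be the fixed point of $y\mapsto y/\alpha-y_0$ and let $y\ge\bar y$. By \eqref{E:W2} and Step~1, $W_{m+1}(y)\ge c\,W_m(y/\alpha-y_0)^\alpha$. Iterating this $i:=\lfloor\sqrt m\rfloor$ times gives
\[
\log W_m(y)\ge\alpha^i\log W_{m-i}(y')-C,\qquad y':=\bar y+\alpha^{-i}(y-\bar y).
\]
For fixed $y$ we have $y'=o((2\alpha)^{m-i})$. So \eqref{E:fF} and scaling give $\log W_{m-i}(y')\ge(\lambda_+-o(1))y'-Cm$. Since $\alpha^im\to0$, we obtain
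\begin{equation}\label{E:W3}
\liminf_{m\to\infty}W_m(y)\ge c\,\e^{\lambda_+y},\qquad y\ge\bar y,
\end{equation}
with $c$ independent of $y$.

\emph{Step 3: A contradiction.} By \eqref{E:W1} and \eqref{E:W3}, there is $h>0$ such that, for every $y\ge\bar y$, the increment $W_m(y)-W_m(y-h)$ is at least $c\,\e^{\lambda_+y}$ for large $m$. Fix an integer $I$ and let $Y:=2\bar y+Ih$. For large $m$,
\[
\int W_m(Y-y')\,\dd W_m(y')\ge\sum_{i=1}^IW_m\bigl(\bar y+(I-i)h\bigr)\,c\,\e^{\lambda_+(\bar y+ih)}\ge c'I\e^{\lambda_+Y}.
\]
Hence $W_{m+1}(\alpha Y)\ge c''I^\alpha\e^{\lambda_+\alpha Y}$. For large $I$ this contradicts \eqref{E:W1}.
\end{proof}

The error in \eqref{E:fF} may be unbounded, but it is asymptotically constant on the scale of the fluctuations.

\begin{lemma}\label{L:incr}
If $l=O(n^{1-\rho})$ is an integer, then $f(n+l)-f(n)=lF'(n)+o(1)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
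Let $\lambda:=F'(n)$, so that $l\lambda=O(1)$, and let $i_*:=\lfloor\sqrt{\log n}\rfloor$. For $0\le i\le i_*$, let $\Theta_i$ be the tangent line to $F$ at $n_i:=2^{-i}n$. Its slope is $\alpha^{-i}\lambda$, and
\[
\Theta_{i+1}(j)+\Theta_{i+1}(k)=\Theta_i(j+k)/\alpha.
\]
Put $\delta_i:=\Theta_i-F\ge0$, $A_i:=4^i(\log n)^2$ and $I_i:=\{t>0\colon\delta_i(t)\le A_i\}$.

Uniformly in $i$, we have $A_i=o(F(n_i))$ and $l=o(n_i)$. The tangent to $F$ at a point $t$ touches the graph only within $(t/2,2t)$, and $F'$ equals $F'(t)$ where it does. Rescaling $n_i$ into $[1,2]$ and using compactness and Lemma~\ref{L:C1}, we find that $I_i\subseteq[n_i/3,3n_i]$ and
\begin{equation}\label{E:slope}
F'=(1+o(1))\alpha^{-i}\lambda\qquad\text{within distance $|l|$ of $I_i$}.
\end{equation}
In particular, shifting a point of $I_i$ by $\pm l$ changes $\delta_i$ by at most $2^i$.

Let $i<i_*$, let $m\in I_i$ be an integer and let $m'\in\{m,m+l\}$. By \eqref{E:rec2} and \eqref{E:fF},
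\[
\Lambda_{m'}\ge\exp\{\Theta_i(m')/\alpha-3A_i\}.
\]
Consider a non-zero term $V(m'-k)\nabla V(k)$ of $\Lambda_{m'}$ with $m-k\notin I_{i+1}$. Then $\delta_{i+1}(m'-k)\ge4A_i-2^{i+1}$, so the term is at most $C\exp\{\Theta_i(m')/\alpha-4A_i+2^{i+1}\}$. All such terms together contribute $o(\Lambda_{m'})$. Up to a factor $1+o(1)$, the ratio $\Lambda_{m+l}/\Lambda_m$ is thus a weighted mean of $V(j+l)/V(j)$ over $j\in I_{i+1}$.

Let $\ep_i$ be the maximum of $|\alpha^i[f(m+l)-f(m)]-l\lambda|$ over integers $m\in I_i$. By the previous paragraph and \eqref{E:rec2}, $\ep_i\le\ep_{i+1}+\alpha^io(1)$, uniformly in $i$. By \eqref{E:fF} and \eqref{E:slope}, $\ep_{i_*}\le C\alpha^{i_*}\log n+o(1)\to0$. Hence $\ep_0\to0$, and $n\in I_0$.
\end{proof}

\subsection{Continuity in $\beta$}
We will use that, for fixed $n$, the mean $V(n)$ is continuous under pointwise convergence of kernels that are dominated by one kernel with summable $\fp$. This follows by dominated convergence in the monotone coupling.

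\begin{lemma}\label{L:beta}
For each $t>0$, the map $\beta\mapsto F_\beta(t)$ is continuous on $\mathcal P$.
\end{lemma}

\begin{proof}
Fix $\beta\in\mathcal P$. By scaling, and by monotonicity and continuity in $t$, it suffices to show that
\begin{equation}\label{E:beta}
\limsup_{\beta'\to\beta}|F_{\beta'}(n)-F_\beta(n)|\le C\log n\qquad\text{for all large integers }n.
\end{equation}

We have $f_{\beta'}\to f_\beta$ pointwise, and $f_{\beta'}\le f_{2\beta}$ for $\beta'\le2\beta$, where $f_{2\beta}$ is sublinear. So, given $\ep>0$, for $\beta'$ close to $\beta$ we have $f_{\beta'}(k)\le f_\beta(k)+\ep k$ for all $k$. Hence $\limsup G_{\beta'}(n)\le G_\beta(n)$. The constant $C''$ in \eqref{E:FG} comes from \eqref{E:G2} and is uniform in $\beta'\le2\beta$. This gives the upper bound on $F_{\beta'}(n)$.

For the lower bound we use a finite-size criterion. Let $\theta$ refer to $\beta$, let $\beta'\ge\beta/2$ and recall $b^\ell$ from the proof of Proposition~\ref{P:key}. Suppose that $P_{\beta'}(b^\ell(n)\ge a)\ge\theta/4$ and that $\ell':=a^{2/s}$ is large and at least $20n\ell$. We claim that
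\begin{equation}\label{E:finite}
P_{\beta'}\bigl(b^{\ell'}(2n)\ge ca^{2\alpha}\bigr)\ge P_{\beta'}\bigl(b^\ell(n)\ge a\bigr)-C(n\ell)^da^{-2\alpha}.
\end{equation}
Indeed, let $X$ count those $y$ with $\ell'/4\le|y|\le\ell'/2$ whose short-edge ball of radius $n$ is joined by an edge to that of the origin. Each candidate edge has length in $(\ell,\ell']$ and kernel value at least $ca^{-2}$. On $\{b^\ell(n)\ge a\}$ we thus have $E(X|\mathscr G)\ge c(\ell')^d=ca^{2\alpha}$. The variance bound \eqref{E:var} holds for the same reason as before, and Chebyshev's inequality gives \eqref{E:finite}.

Put $a_0:=V_\beta(n)/2$ and $\ell_0^d:=V_\beta(n)^{\alpha+1/2}$. By \eqref{E:trunc} and Proposition~\ref{P:log},
\[
E_\beta\bigl[b(n)-b^{\ell_0}(n)\bigr]\le V_\beta(n)^{1/\alpha-(1/\alpha-1)(\alpha+1/2)+o(1)}=o(V_\beta(n)).
\]
So Theorem~\ref{T:shape} gives $P_\beta(b^{\ell_0}(n)\ge a_0)>\theta/2$ for large $n$. The event depends on finitely many edges, so the bound persists for $\beta'$ near $\beta$.

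Now iterate \eqref{E:finite} with radii $2^in$, $a_{i+1}:=ca_i^{2\alpha}$ and $\ell_{i+1}:=a_i^{2/s}$. Then $\ell_i^d\le Ca_i^{\alpha+1/2}$ for all $i$, so the total loss is at most $C\sum_i(2^in)^da_i^{1/2-\alpha}$. This tends to zero as $n\to\infty$, which also verifies the hypotheses of \eqref{E:finite} at each step. Hence
\[
f_{\beta'}(2^in)\ge\log a_i-C\ge(2\alpha)^i(\log a_0-C).
\]
Letting $i\to\infty$ gives $F_{\beta'}(n)\ge f_\beta(n)-C$, and \eqref{E:fF} completes the proof of \eqref{E:beta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dist}]
Define $L_\beta(r):=F_\beta^{-1}(d\log r)$. Then $L_\beta(r^\gamma)=\frac12L_\beta(r)$, which is the periodicity of $\phi_\beta$ because $\gamma^\Delta=\frac12$. Moreover,
\[
rL_\beta'(r)=d/F_\beta'(L_\beta(r)).
\]
So (1) follows from Lemmas~\ref{L:F} and~\ref{L:C1}. Joint continuity follows from Lemma~\ref{L:beta} and monotonicity.

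Let $a_\beta(r):=\min\{n\colon R_n\ge r\}$. Lemma~\ref{L:incr} gives $R_{a_\beta(r)}\sim r$. By \eqref{E:fF}, $F_\beta(a_\beta(r))=d\log r+O(\log\log r)$, which is \eqref{E:center}. In particular, $F_\beta'(a_\beta(r))\sim F_\beta'(L_\beta(r))$.

Fix $t\in\R$ and put $n:=a_\beta(r)+\lceil t\,rL_\beta'(r)\rceil$. Lemma~\ref{L:incr} gives $R_n/r\to\e^t$. If $|x|/r\to z$, then \eqref{E:point} shows
\[
P\bigl(D(0,x)<n\bigr)\to\theta^2\bigl(1-\exp\{-\e^{st}z^{-s}\}\bigr)=\theta^2P\bigl(\log z+\tfrac1s\log\mathcal E<t\bigr).
\]
Finally, $P(0,x\in\CC)\to\theta^2$ by mixing, and the probability that $0$ and $x$ lie in the same finite cluster tends to zero. This proves \eqref{E:gumbel}.
\end{proof}

\section{Proof of Theorem~\ref{T:any}}\label{S:any}

Fix $\beta$ and $\LL$. In this section $F(t):=d\,\LL^{-1}(t)$ denotes the \emph{target} function. It is $C^3$, with $F'>0>F''$ and $F(2t)=2\alpha F(t)$. Hence $F\asymp t^\rho$, $F'\asymp t^{\rho-1}$ and $-F''\asymp t^{\rho-2}$.

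\subsection{Construction of the kernel}
We first find an asymptotic solution of \eqref{E:rec2}, with $\theta=1$, that has the desired growth. Put $Q:=F'/\sqrt{-F''}$, so that $Q(2t)=\sqrt{2\alpha}\,Q(t)$. Let $V_*$ be a growth sequence with $V_*(1)>0$ and
\begin{equation}\label{E:target}
V_*(n)=A\,Q(n)^{-\alpha/(2\alpha-1)}\e^{F(n)}\qquad\text{for large }n.
\end{equation}
Since $\nabla V_*(k)\sim F'(k)V_*(k)$, Laplace's method gives
\[
\Lambda_n^*:=\Lambda_n(V_*,V_*)\sim\sqrt\pi\,Q(n/2)\,V_*(n/2)^2,
\]
where \eqref{E:target} is also used at non-integer arguments. The exponent in \eqref{E:target} is chosen so that $V_*(n)/(\Lambda_n^*)^\alpha$ tends to a positive multiple of $A^{1-2\alpha}$. We fix $A$ so that
\begin{equation}\label{E:target2}
V_*(n)\sim\kappa(\beta\Lambda_n^*)^\alpha.
\end{equation}
The function $f_*:=\log V_*$ satisfies $f_*(t)=F(t)+O(\log t)$ and $f_*'(t)=F'(t)+O(1/t)$ for large $t$.

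Next we introduce a family of kernels. Let
\[
\omega(y):=\int_0^y\frac{\dd t}{\sqrt{\log(\e+t)}}.
\]
For a constant $C_0$ chosen below, let $\mathscr H$ be the set of $h\colon[0,\infty)\to\R$ with
\[
-C_0\le h(0)\le0\qquad\text{and}\qquad|h(y)-h(y')|\le|\omega(y)-\omega(y')|.
\]
This set is convex and compact for locally uniform convergence. For $h\in\mathscr H$, let $J_h:=\infty$ on the neighbors of the origin, and otherwise
\[
J_h(x):=\beta|x|^{-s}\exp\bigl\{h\bigl(\log^+(\kappa|x|^d)\bigr)\bigr\}.
\]
Since $\omega'\to0$, every $J_h$ obeys \eqref{E:RV}. Also $J_h\le J_\omega$ and $\theta=1$. With $f$ and $\Lambda_n$ computed for $J_h$, define the errors
\[
\xi(n):=f(n)-f_*(n),\qquad\lambda(n):=\log(\Lambda_n/\Lambda_n^*),\qquad n\ge2.
\]
As $\log(\kappa R_n^d)=f(n)$, the relations \eqref{E:rec} and \eqref{E:target2} give, for each fixed $h$,
\begin{equation}\label{E:control}
\xi(n)=\alpha\bigl[\lambda(n)+h(f(n))\bigr]+o(1).
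\end{equation}

We would like $h(f(n))$ to cancel $\lambda(n)$, but $h$ must stay in $\mathscr H$. We therefore truncate and take an envelope. Put $\mu(m):=\min\{-\lambda(m),\frac12\omega(f(m))\}$.

\begin{lemma}\label{L:fixed}
For a suitable $C_0$ there is $h\in\mathscr H$ such that
\begin{equation}\label{E:feedback}
h(y)=\max_{m\ge2}\,\bigl[\mu(m)-|\omega(y)-\omega(f(m))|\bigr],\qquad y\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Denote the right side by $\tilde h(y)$. Since $f(m)\ge\log m$, the $m$-th term is at most $\omega(y)-\frac12\omega(\log m)$. Since $\Lambda_2=1$ and $J_h\le J_\omega$, the term $m=2$ is at least $-C_0-\omega(y)$ for a constant $C_0$ that works for all $h\le\omega$. We use this constant to define $\mathscr H$. Then $\tilde h\in\mathscr H$.

On a bounded range of $y$, only a fixed finite set of $m$ matters, whatever $h$ is. Each $V(k)$ is continuous in $h$, so $h\mapsto\tilde h$ is continuous. The Schauder--Tychonoff theorem provides a fixed point.
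\end{proof}

\subsection{Convergence to the target}
We fix this $h$ and show that $\xi(n)\to0$. Write $\eta_n:=(\log n)^{-1/2}$.

\begin{lemma}\label{L:lower}
We have $\xi(n)\ge-o(1)$, $\lambda(n)\ge-o(1)$ and $f(n)\asymp F(n)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{E:feedback}, $h(f(n))\ge\mu(n)$. Let $n$ be large. If $\mu(n)=-\lambda(n)$, then \eqref{E:control} gives $f(n)\ge F(n)-C\log n$. Otherwise $h(f(n))\ge\frac12\omega(f(n))\ge c\eta_nf(n)$, and \eqref{E:rec} and \eqref{E:Lam} give
\[
f(n)\ge(1+c\eta_n)\,\alpha\bigl[f(\lfloor n/2\rfloor)+f(\lceil n/2\rceil)\bigr].
\]
So the positive numbers $a_i:=\min\{f(n)/F(n)\colon2^i\le n\le2^{i+1}\}$ satisfy, for large $i$,
\[
a_{i+1}\ge\min\bigl\{1-1/i,\ (1+c/\sqrt i)\,a_i\bigr\}.
\]
Since $\sum i^{-1/2}=\infty$, we have $a_{i+1}\ge1-1/i$ for some large $i$, and then for all larger $i$. Thus $f(n)\ge(1-C/\log n)F(n)$. By \eqref{E:Lam}, for large $n$,
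\[
-\lambda(n)\le CF(n)/\log n<\tfrac12\omega(f(n)).
\]
Hence $\mu(n)=-\lambda(n)$ eventually, and \eqref{E:control} gives $\xi(n)\ge-o(1)$.

It follows that $V_*\le(1+\ep)V+C_\ep\mathbf 1$ for each $\ep>0$. As $V(n)=o(\Lambda_n)$, bilinearity and \eqref{E:Lam} give $\lambda(n)\ge-o(1)$. Now \eqref{E:feedback} shows that $h$ is bounded above. So $\fp(x)\le C|x|^{-s}$, and \eqref{E:G2} gives $f=O(F)$.
\end{proof}

Since $f\asymp F$ and $\log\Lambda_n\sim f(n)/\alpha$, we can fix $\delta\in(0,\frac14)$ such that the terms with $k\notin[\delta n,(1-\delta)n]$ contribute $o(\Lambda_n)$ to $\Lambda_n=\sum_kV(n-k)\nabla V(k)$. We measure the error inherited from smaller scales by
\[
\Xi_n:=\max_{\delta n\le j<n}\xi(j)^+,\qquad\ep_n:=\max\Bigl\{n^{-\rho/2},\ \max_{\delta n\le j<n}\frac{\xi(j)}{F(j)}\Bigr\}.
\]
The sequence $\ep_n$ is bounded, $\Xi_n\le\ep_nF(n)$ and $\log n=o(\eta_n\ep_nF(n))$. For $\delta n\le k\le(1-\delta)n$,
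\begin{equation}\label{E:term}
f(k)+f(n-k)\le\frac{1+\ep_n}\alpha F(n)-c\Bigl(\frac kn-\frac12\Bigr)^2F(n)+C\log n.
\end{equation}
As $\log\Lambda_n^*=F(n)/\alpha+O(\log n)$, this implies
\begin{equation}\label{E:lamup}
\lambda(n)\le\ep_nF(n)/\alpha+C\log n.
\end{equation}

Let $m=m(n)$ attain the maximum in \eqref{E:feedback} at $y=f(n)$. Put
\[
\tau:=\min\{1,|n-m|/n\}\qquad\text{and}\qquad g_n:=\min\{|f(n)-f(m)|,\,f(n)\}.
\]
Since $\omega'\ge c\eta_n$ on $[0,2f(n)]$ and $\mu\le-\lambda$, \eqref{E:control} gives
\begin{equation}\label{E:main}
\xi(n)\le\alpha[\lambda(n)-\lambda(m)]-c\eta_ng_n+o(1).
\end{equation}
The next lemma bounds the two terms on the right. Its main point is that $\Xi_n$ appears in (1) with coefficient one, although $\Lambda_n$ is quadratic in $V$.

\begin{lemma}\label{L:two}
As $n\to\infty$:
\begin{enumerate}
\item $\lambda(n)-\lambda(m)\le\Xi_n+C\sqrt{\ep_n}\,\tau F(n)+o(1)$;
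\item $g_n\ge c\tau F(n)-\xi(n)^+-o(1)$;
\item for each $\tau_0>0$ there is $c(\tau_0)>0$ such that $g_n\ge c(\tau_0)F(n)$ whenever $\tau\ge\tau_0$ and $n$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Recall that $\lambda$ is bounded below. If $\tau>\min\{\sqrt{\ep_n},\delta/2\}$, then $\sqrt{\ep_n}\le C\tau$ and the claim follows from \eqref{E:lamup}. So assume $\tau\le\min\{\sqrt{\ep_n},\delta/2\}$.

By \eqref{E:term} and the lower bound on $\lambda$, all but $o(\Lambda_n)$ of $\Lambda_n$ comes from those $k\in[\delta n,(1-\delta)n]$ with $|k-n/2|\le C\sqrt{\ep_n}\,n$. Compare these terms with the terms of $\Lambda_m$ that have the same $k$. For one such $k$ we get
\begin{align*}
\log(\Lambda_n/\Lambda_m)&\le f(n-k)-f(m-k)+o(1)\\
&\le f_*(n-k)-f_*(m-k)+\Xi_n+o(1),
\end{align*}
where we used $\xi(m-k)\ge-o(1)$. By \eqref{E:target2}, $\log(\Lambda_n^*/\Lambda_m^*)=[f_*(n)-f_*(m)]/\alpha+o(1)$. Since $F'(n)/\alpha=F'(n/2)$, both $f_*(n-k)-f_*(m-k)$ and $[f_*(n)-f_*(m)]/\alpha$ equal
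\[
(n-m)F'(n/2)+O\bigl(\sqrt{\ep_n}\,\tau F(n)\bigr).
\]
Subtracting gives (1).

(2) If $m<\sqrt n$, then $f(m)=o(f(n))$ and the claim is clear. Let $m\ge\sqrt n$. By the choice of $m$ and the definition of $\mathscr H$,
\[
h(f(m))\le h(f(n))+|\omega(f(n))-\omega(f(m))|=\mu(m)\le-\lambda(m).
\]
So $\xi(m)=o(1)$ by \eqref{E:control} and Lemma~\ref{L:lower}. It remains to note that $|f_*(n)-f_*(m)|\ge c\tau F(n)$.

(3) It suffices to show that $f(j+l)-f(j)\ge cF(l)$ when $l$ is large and $j\le l/\tau_0$. Choose $\delta'>0$ such that $f(j)\le\frac12f(l)$ for $j\le\delta'l$. The claim is clear for such $j$. For larger $j$, let $j'\le j/2$ be the smaller index attaining $(f\oplus f)(j)$. Proposition~\ref{P:log} gives
\[
f(j+l)-f(j)\ge\alpha[f(j'+l)-f(j')]-o(F(l)).
\]
A bounded number of such steps leads to the case $j\le\delta'l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:any}]
\emph{Step 1: The relative error decays.} We claim that, for large $n$,
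\begin{equation}\label{E:gain}
\xi(n)\le(1-c\eta_n)\,\ep_nF(n).
\end{equation}
If $\tau\le c'\sqrt{\ep_n}$, then \eqref{E:main} and Lemma~\ref{L:two}(1) give $\xi(n)\le\alpha(1+Cc')\ep_nF(n)+o(1)$. This suffices if $c'$ is fixed small enough.

Now let $\tau>c'\sqrt{\ep_n}$. By \eqref{E:lamup} and \eqref{E:main},
\[
\xi(n)\le\ep_nF(n)+C\log n-c\eta_ng_n.
\]
In particular $\xi(n)\le2\ep_nF(n)$, and it is enough to show that $g_n\ge c\ep_nF(n)$. If $\ep_n$ is below a small constant, this follows from Lemma~\ref{L:two}(2). Otherwise $\tau$ is bounded below, and it follows from Lemma~\ref{L:two}(3). This proves \eqref{E:gain}.

Since $\eta_n\log n\to\infty$, for all large $n$ we have
\[
(1-c\eta_n)\max\bigl\{n^{-\rho/2},(\log\delta n)^{-2}\bigr\}\le(\log n)^{-2}.
\]
Induction based on \eqref{E:gain} then gives $\xi(n)\le CF(n)/(\log n)^2$. Consequently $\sqrt{\ep_n}=O(1/\log n)=o(\eta_n)$.

\emph{Step 2: The absolute error decays.} Insert Lemma~\ref{L:two}(1,2) into \eqref{E:main} to get
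\[
\xi(n)\le\alpha\,\Xi_n+\bigl(C\sqrt{\ep_n}-c\eta_n\bigr)\tau F(n)+C\eta_n\xi(n)^++o(1).
\]
By Step~1 the second term is eventually non-positive. Hence $\xi(n)^+\le\bar\alpha\,\Xi_n+o(1)$, where $\bar\alpha=(1+\alpha)/2<1$. This shows first that $\xi^+$ is bounded, and then that its limit superior is zero. With Lemma~\ref{L:lower} we conclude that $\xi(n)\to0$.

\emph{Step 3: The kernel is admissible.} Since $V\sim V_*$, also $\lambda(n)\to0$, and \eqref{E:control} gives $h(f(n))\to0$. The sequence $f$ tends to infinity with bounded increments, and $\omega'\to0$. So $h(y)\to0$ as $y\to\infty$. The kernel $\fq:=J_h/\beta$ therefore satisfies $\fq(x)\sim|x|^{-s}$ and is infinite on the neighbors of the origin. As $f\sim F$, the function $F_\beta$ of Lemma~\ref{L:F} equals $F$. Thus $L_\beta(r)=F^{-1}(d\log r)=\LL(\log r)$.
\end{proof}

For these kernels, \eqref{E:target} gives $F(n)-f(n)\sim\frac{\alpha\rho}{2(2\alpha-1)}\log n$. Hence $a_\beta(r)-L_\beta(r)\asymp(\log r)^{\Delta-1}\log\log r$, so the error term in \eqref{E:center} cannot be improved in general.

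\end{document}
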